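\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering, headheight=14pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\renewcommand\labelenumi{(\roman{enumi})}
\renewcommand\theenumi\labelenumi

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Leb}{\mathcal L}
\newcommand{\Haus}{\mathcal H}
\newcommand{\AD}{\mathcal D}
\newcommand{\metric}{\mathsf d}
\newcommand{\apD}{\operatorname{ap}\nabla}
\DeclareMathOperator{\BV}{BV}
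\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\title[Zimmer's conjecture for Lipschitz and Sobolev actions]{Zimmer's conjecture almost everywhere for Lipschitz and Sobolev actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an almost everywhere form of Zimmer's conjecture for volume-preserving actions whose derivatives need not be continuous. If a group with property (T) acts by approximately differentiable maps and preserves a measurable Riemannian metric, then almost every ergodic component is a homogeneous space of a compact Lie group, of dimension at most that of the manifold. It follows that Lipschitz, Sobolev and $\BV$ actions of higher-rank lattices have almost every orbit finite, in the whole conjectured range of dimensions. For $\BV$ maps this is optimal. The image itself is finite for Sobolev homeomorphisms of closed orientable surfaces, and for bi-Lipschitz homeomorphisms with $\BV$ differential.
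\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns \emph{Zimmer's conjecture for actions that are not continuously differentiable}. Let $M$ be a closed connected Riemannian manifold of dimension $d$, with normalized volume $\mu$. Let $G$ be a connected semisimple real linear Lie group whose simple factors all have real rank at least two. Denote by $n(G)$ the least dimension of a nontrivial real representation of its Lie algebra $\mathfrak g$. Denote by $c(G)$ the least positive dimension of a homogeneous space of a compact form of a simple factor of $\mathfrak g_{\mathbb C}$. For a volume-preserving action of a lattice $\Gamma<G$ on $M$, the conjecture predicts that
\begin{align}
 d<n(G)\quad&\Longrightarrow\quad\text{the action preserves a Riemannian metric},\tag{Z1}\label{eq:Z1}\\
 d<\min\{n(G),c(G)\}\quad&\Longrightarrow\quad\text{the action has finite image};\tag{Z2}\label{eq:Z2}
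\end{align}
see \cite[Conjecture 1.2]{BFH22}, where $c(G)$ is called $d(G)$. For $G=\SL_n(\R)$ both conditions read $d<n$.

The conjecture does not prescribe the regularity of the action. Brown, Fisher and Hurtado point out in \cite{BFH22} that most of the evidence needs at least $C^1$, although the statement might hold for homeomorphisms. Its starting point, cocycle superrigidity, applies as soon as a derivative exists almost everywhere. We work at this level of regularity.

\subsection{Actions Below $C^1$}
Let $\AD(M)$ be the group of invertible $\mu$-preserving maps $T$, modulo null sets, such that $T$ and $T^{-1}$ are approximately differentiable almost everywhere. An action through $\AD(M)$ is \emph{log-integrable} if $\log^+|\apD\gamma|\in L^1(\mu)$ for every $\gamma\in\Gamma$. Volume-preserving actions by Lipschitz, $W^{1,1}$ or $\BV$ maps are of this kind. So are volume-preserving actions by maps satisfying a Lusin--Lipschitz inequality
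\begin{equation}\label{eq:LL}
 \metric(Tx,Ty)\le e^{g(x)+g(y)}\,\metric(x,y),\qquad g\in L^1(\mu),
\end{equation}
a class which contains the flow maps of incompressible $W^{1,p}$ velocity fields with $p>1$.

Bru\'e, Colombo and Johansson \cite{BCJ} showed that Lyapunov exponents still govern the separation of orbits for maps satisfying \eqref{eq:LL} with $g\in L^p$, $p>1$. Their device is to discard a set of points of small measure, outside of which any two nearby points are moved according to the approximate differential \cite[Lemma 4.5]{BCJ}. They do this for one fixed iterate, and invariance of the measure carries the estimate to all times. We do it for the generators of a group, and property (T) carries the estimate to the whole group. Our results are the following.
\begin{enumerate}
 \item For groups with property (T), we determine the \emph{ergodic components} of actions that preserve a measurable metric, or that have small Lyapunov exponents.
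 \item We prove \eqref{eq:Z1} and \eqref{eq:Z2} \emph{on almost every ergodic component}, for all lattices and all log-integrable actions.
 \item We deduce that the \emph{image is finite} for two classes of non-smooth homeomorphisms.
\end{enumerate}

\subsection{Measurable Metrics and Lyapunov Exponents}

\begin{definition}
An ergodic $\Gamma$-invariant probability measure $\nu$ is \emph{homogeneous of dimension $k$} if the action on $\nu$ is measurably isomorphic to the action of $\Gamma$ on $K/L$ with its Haar measure, where $K$ is a compact Lie group, $L$ is a closed subgroup, $\dim K/L=k$, and $\Gamma$ acts through a homomorphism to $K$ with dense image.
\end{definition}

Thus a homogeneous measure is a copy of an isometric action on a closed $k$-manifold. If $k=0$, it is carried by a finite orbit.

\begin{theorem}[Structure of Ergodic Components]\label{thm:structure}
Let $\Gamma$ be a countable group with property (T) which acts through $\AD(M)$ and preserves a measurable Riemannian metric. Then almost every ergodic component of $\mu$ is homogeneous of dimension at most $d$.
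\end{theorem}

For smooth actions, Zimmer \cite{Z91} proved under the same hypotheses that the spectrum is discrete. This describes ergodic components as homogeneous spaces of compact groups, but allows the groups to be profinite. The lattice $\SL_n(\Z)$ has many infinite profinite actions, and excluding them is the main difficulty. Property (T) cannot be dropped, since there are weakly mixing diffeomorphisms that preserve a measurable metric \cite{GK}.

The hypothesis can also be stated in terms of exponents. Fix a finite symmetric generating set $S\ni e$, and let $w_n$ be a product of $n$ independent uniform elements of $S$. For a log-integrable action and an ergodic component $\nu$, the largest modulus of the Lyapunov exponents of this random walk is
\begin{equation}\label{eq:chi}
 \chi(\nu)=\lim_{n\to\infty}\frac1n\,\mathbb E\int\log\max\big\{|\apD w_n|,\,|(\apD w_n)^{-1}|\big\}\,d\nu .
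\end{equation}
Let $\kappa=\kappa(\Gamma,S)\in(0,1)$ be the spectral constant in \eqref{eq:gap} below.

\begin{theorem}[Lyapunov Gap]\label{thm:gap}
Consider a log-integrable action of a countable group with property (T). Almost every ergodic component $\nu$ of $\mu$ either is homogeneous of dimension at most $d$, or satisfies $\chi(\nu)\ge|\log\kappa|/d^2$.
\end{theorem}

\subsection{Zimmer's Conjecture Almost Everywhere}

\begin{theorem}\label{thm:lattice}
Consider a log-integrable action of a lattice $\Gamma<G$ on $M$.
\begin{enumerate}
 \item If $d<n(G)$, almost every ergodic component of $\mu$ is homogeneous of dimension at most $d$.
 \item If $d<\min\{n(G),c(G)\}$, almost every orbit is finite.
\end{enumerate}
\end{theorem}

For example, a lattice in $\SL_n(\R)$, $n\ge3$, has no ergodic volume-preserving Lipschitz or Sobolev action in dimension $0<d<n$. The action of $\SL_n(\Z)$ on $\T^n$ shows that this range is sharp. The conclusion of (ii) is also the best possible for log-integrable actions. In every dimension, every lattice acts faithfully by volume-preserving $\BV$ maps that satisfy \eqref{eq:LL}; see Subsection~\ref{subsec:example}.

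\subsection{Finiteness of the Image}
For actions by homeomorphisms one expects \eqref{eq:Z2} literally. We obtain it in two cases.

\begin{theorem}[Surfaces]\label{thm:surface}
Let $\Sigma$ be a closed connected orientable surface. Let a countable group $\Gamma$ with property (T) act on $\Sigma$ by area-preserving homeomorphisms that are approximately differentiable almost everywhere, for instance bi-Lipschitz or of class $W^{1,1}$. If the image of $\Gamma$ in the mapping class group is finite, then the action has finite image.
\end{theorem}

The condition on mapping classes is automatic for the sphere and the torus, whose mapping class groups are finite and virtually free, respectively. By \cite{FaMa}, it is automatic in every genus when $\Gamma$ is a lattice in $G$.

\begin{theorem}[Differentials of Bounded Variation]\label{thm:BV}
Let a lattice $\Gamma<G$ act on $M$ by volume-preserving bi-Lipschitz homeomorphisms whose differentials are of class $\BV$ in charts. If $d<\min\{n(G),c(G)\}$, then the action has finite image.
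\end{theorem}

Our method stops short of \eqref{eq:Z2} for general bi-Lipschitz actions in dimension $d\ge3$. Theorem~\ref{thm:lattice} reduces that case to the following question, which we leave open.

\begin{question}
Let a lattice $\Gamma<G$ act on $M$ by volume-preserving bi-Lipschitz homeomorphisms, with almost every orbit finite. Must the image be finite?
\end{question}

\subsection{Connections to Previous Literature}
\begin{itemize}
\item \emph{Differentiable actions.} Many cases of the conjecture, including lattices in $\SL_n(\R)$, were proved by Brown, Fisher and Hurtado \cite{BFH22,BFH20,BFH26}. Further non-split groups are treated in \cite{ABZ}, and $C^1$ actions in dimension up to the rank in \cite{BDZ}. The recent preprint \cite{PT} studies Zimmer's conjectures for groups with property (T) and settles the one on area-preserving actions on surfaces, for sufficiently regular diffeomorphisms. These works use continuous derivatives. We claim novelty only for actions that are not $C^1$.
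\item \emph{Actions by homeomorphisms.} The results we know of in this category concern dimension one \cite{DH}, or rely on torsion in the group and on the topology of the manifold, as in \cite{BV}. Theorem~\ref{thm:lattice} restricts neither the torsion nor the topology.
\item \emph{Ideas that we borrow.} Besides the linearization of \cite{BCJ}, we use Zimmer's idea \cite{Z91} of applying property (T) to kernels concentrated near the diagonal. The existence of measurable metrics in Section~\ref{sec:metrics} is in substance also due to him \cite{Z84,Zbook}. Excluding small subgroups by doubling a displacement is classical in the solution of Hilbert's fifth problem \cite{MZ}. Proposition~\ref{prop:stability} adapts Thurston's stability theorem \cite{Th}. The main new step is Proposition~\ref{prop:key}.
\end{itemize}

\subsection{Notation}
We write $|\cdot|$ for Euclidean and operator norms, $B_r(x)$ for balls, $\Leb^d$ for Lebesgue measure and $\Haus^{d-1}$ for Hausdorff measure. Constants $C$ may change between lines. Since $\Gamma$ is countable, we discard invariant null sets without comment.

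\section{Framework and motivations}

Continuity plays no role in Theorems~\ref{thm:structure}--\ref{thm:lattice}, so we may cut the manifold into pieces and work in $\R^d$.

\subsection{Linearizable Actions}
Let $X\subset\R^d$ be a bounded Borel set. Suppose that $\Gamma$ acts on $X$ by Borel bijections preserving a probability measure $\nu$, which may be singular. Let $D:\Gamma\times X\to\GL_d(\R)$ be a Borel cocycle, that is, $D(\gamma\gamma',x)=D(\gamma,\gamma'x)D(\gamma',x)$ almost everywhere.

\begin{assumption}\label{ass}
For every $\gamma\in\Gamma$ and $\eps>0$ there are $\delta>0$ and a Borel set $A$ with $\nu(A)>1-\eps$ such that
\begin{equation}\label{eq:lin}
 |\gamma y-\gamma x-D(\gamma,x)(y-x)|\le\eps|y-x|\qquad\text{for all }x,y\in A\text{ with }|x-y|<\delta .
\end{equation}
\end{assumption}

This is the conclusion of \cite[Lemma 4.5]{BCJ}. It matters that the exceptional set consists of points and not of pairs, because we will apply \eqref{eq:lin} to families of pairs that are null for $\nu\otimes\nu$.

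An \emph{invariant metric} is a Borel map $P:X\to\GL_d(\R)$ such that
\begin{equation}\label{eq:O}
 O(\gamma,x):=P(\gamma x)D(\gamma,x)P(x)^{-1}\ \text{ is orthogonal for all $\gamma$ and $\nu$-a.e. $x$}.
\end{equation}
We call $D$ log-integrable if $\log^+|D(\gamma,\cdot)|\in L^1(\nu)$ for all $\gamma$. In that case $\chi(\nu)$ is defined by \eqref{eq:chi} with $D(w_n,\cdot)$ in place of $\apD w_n$; the limit exists by subadditivity.

\subsection{Approximately Differentiable Actions}
Partition $M$ into finitely many Borel sets, each relatively compact in a chart, and map them to disjoint bounded subsets of $\R^d$. This identifies $M$ with a bounded Borel set $X$, and $\mu$ with a measure equivalent to $\Leb^d|_X$. Almost every point of a Borel set is a density point, so an action through $\AD(M)$ becomes an action on $X$ by almost everywhere approximately differentiable maps. Invariant metrics, log-integrability and $\chi$ are unaffected.

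\begin{lemma}\label{lem:reduction}
The map $D(\gamma,x)=\apD\gamma(x)$ is a cocycle, and Assumption~\ref{ass} holds for almost every ergodic component of $\mu$.
\end{lemma}

\begin{proof}
By Whitney's theorem \cite[3.1.16]{Fed}, for every $\gamma$ and $\eps$ there are $\Phi\in C^1(\R^d;\R^d)$ and a compact set $A\subset X$ with $\mu(A)>1-\eps$ on which $\gamma=\Phi$ and $\apD\gamma=\nabla\Phi$. Taylor's formula for $\Phi$ gives \eqref{eq:lin}.

Since $\gamma'$ preserves $\mu$, almost all of $X$ is covered by countably many sets on which $\gamma'=\Phi'$, $\gamma\gamma'=\Phi\circ\Phi'$, $D(\gamma',\cdot)=\nabla\Phi'$ and $D(\gamma,\gamma'\cdot)=\nabla\Phi\circ\Phi'$, for $C^1$ maps $\Phi,\Phi'$. The chain rule at density points gives the cocycle identity. Applied to $\gamma^{-1}\gamma$, it shows that $D$ is invertible.

Finally, let $A_{\gamma,k}$ be the set obtained for $\eps=2^{-k}$. Then $\sum_k\mu(X\setminus A_{\gamma,k})<\infty$. Hence almost every ergodic component $\nu$ satisfies $\nu(A_{\gamma,k})\to1$ for all $\gamma$.
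\end{proof}

\subsection{An Example}\label{subsec:example}
A lattice $\Gamma<G$ is finitely generated and linear, hence residually finite. Let $Q_j$, $j\ge1$, be finite quotients that separate its elements, and put $N_j=\#Q_j$. Take consecutive intervals $I_j\subset\T$ of length $2^{-j}/N_j$, and cut $I_j$ into $N_j$ equal intervals labelled by $Q_j$. Let $\Gamma$ permute the corresponding slabs of $\T^d$ by translations, and fix all other points.

This action is faithful and preserves volume. Each element is of class $\BV$, because its jumps add up to at most $C\sum_jN_j|I_j|<\infty$. Let $\rho$ be the distance to the boundaries of the slabs. Then \eqref{eq:LL} holds with $g=\log^+(\diam(\T^d)/\rho)$, and $g\in L^p$ for all $p<\infty$ since $\sum_j|I_j|\log^p(N_j/|I_j|)<\infty$.

\section{Elements of Ergodic Theory and Rigidity}

We collect the results on groups that we will quote.

\subsection{Property (T)}
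Our reference is \cite{BHV}. Lattices in $G$ have property (T). A countable group with property (T) is finitely generated and has finite abelianization. The property passes to quotients, finite-index subgroups and finite extensions. There is $\kappa\in(0,1)$ such that, for every unitary representation $\pi$,
\begin{equation}\label{eq:gap}
 \|\mathcal A^n-\Pi\|\le\kappa^n,\qquad\mathcal A=\frac1{\#S}\sum_{s\in S}\pi(s),
\end{equation}
where $\Pi$ is the orthogonal projection onto the invariant vectors. Consequently
\begin{equation}\label{eq:almost}
 \|\xi-\Pi\xi\|\le(1-\kappa)^{-1}\max_{s\in S}\|\pi(s)\xi-\xi\|.
\end{equation}

Countable subgroups of $\GL_2(\mathbb C)$ have the Haagerup property \cite{GHW}, so those with property (T) are finite. Lifting to $\mathrm{SU}(2)$, we see that every homomorphism from a countable group with property (T) to $\SO(3)$ has finite image.

\subsection{Discrete Spectrum}

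\begin{theorem}[Mackey \cite{Mac}]\label{thm:Mackey}
Let $\Gamma$ act ergodically on a standard probability space, preserving the measure. Suppose that every indicator function has a precompact orbit in $L^2$. Then the action is isomorphic to the action on $K/L$, for some compact metrizable group $K$, closed subgroup $L$, and homomorphism $\Gamma\to K$ with dense image.
\end{theorem}

\subsection{Superrigidity}

\begin{theorem}\label{thm:super}
Let $\Gamma<G$ be a lattice.
\begin{enumerate}
 \item \textup{(Zimmer \cite{Zbook}, Fisher--Margulis \cite[Theorem 1.4]{FM}.)} If $d<n(G)$, every log-integrable cocycle into $\GL_d(\R)$ over an ergodic probability-preserving action of $\Gamma$ is measurably cohomologous to a cocycle with values in a compact subgroup.
 \item \textup{(Margulis \cite{Mar}; see also \cite{BFH22}.)} If $\Gamma$ has a homomorphism with dense image in a compact connected simple Lie group, then that group is a compact form of a simple factor of $\mathfrak g_{\mathbb C}$.
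\end{enumerate}
\end{theorem}

\section{Invariant Metrics and Lyapunov Exponents}\label{sec:metrics}

\begin{proposition}\label{prop:metric}
Let $\Gamma$ have property (T), let $\nu$ be ergodic, and let $D$ be a cocycle into $\GL_d(\R)$. An invariant metric exists in each of the following cases:
\begin{enumerate}
 \item $d=2$;
 \item $D$ is log-integrable and $\chi(\nu)<|\log\kappa|/d^2$;
 \item $D$ is log-integrable, $\Gamma$ is a lattice in $G$, and $d<n(G)$.
\end{enumerate}
\end{proposition}

Case (iii) is Theorem~\ref{thm:super}(i), since a compact subgroup is conjugate into $\mathrm O(d)$. The other two cases rest on a standard lemma. A unitary representation $\sigma$ of $\GL_d(\R)$ on a separable space $H$ induces one of $\Gamma$ on $L^2(X,\nu;H)$. Its invariant vectors are the maps $f$ with $f(\gamma x)=\sigma(D(\gamma,x))f(x)$.

\begin{lemma}\label{lem:C0}
Suppose that the matrix coefficients of $\sigma$ vanish at infinity, and that the induced representation has an invariant vector $f\ne0$. Then $D$ has an invariant metric.
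\end{lemma}

\begin{proof}
Choose $f_0\neq0$ in the essential range of $f$, and set
\[
 \Omega(x)=\big\{u\in\GL_d(\R):\|f(x)-\sigma(u)f_0\|<\|f_0\|/2\big\}.
\]
This set is open, and $\Omega(\gamma x)=D(\gamma,x)\Omega(x)$. It is nonempty for $x$ in a set of positive measure, hence almost everywhere by ergodicity. If $u,u'\in\Omega(x)$, then $\operatorname{Re}\langle\sigma(u^{-1}u')f_0,f_0\rangle>\|f_0\|^2/2$. So $\Omega(x)$ is relatively compact. Integrating against Haar measure, we get a positive definite matrix $Q(x)=\int_{\Omega(x)}uu^T\,du$, which satisfies $Q(\gamma x)=D(\gamma,x)Q(x)D(\gamma,x)^T$. Then $P=Q^{-1/2}$ satisfies \eqref{eq:O}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:metric}]
(i) The group $\GL_2(\R)$ has the Haagerup property \cite{CCJJV}. That is, it has a representation $\sigma$ with coefficients vanishing at infinity and with almost invariant unit vectors. By dominated convergence, the corresponding constant maps are almost invariant in $L^2(X,\nu;H)$. By \eqref{eq:almost} there is a nonzero invariant vector, and Lemma~\ref{lem:C0} applies.

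(ii) Take for $\sigma$ the left regular representation. The induced representation comes from the action $\gamma(x,u)=(\gamma x,D(\gamma,x)u)$ on $X\times\GL_d(\R)$. Let $U_R=X\times\{u:|u|,|u^{-1}|\le e^R\}$. Haar measure is $|\det u|^{-d}\,d\Leb^{d^2}$, so $U_R$ has measure at most $Ce^{2d^2R}$.

Fix $\chi'$ with $\chi(\nu)<\chi'<|\log\kappa|/d^2$. By Markov's inequality there is $c>0$ such that, for large $n$, both $|D(w_n,x)|$ and $|D(w_n,x)^{-1}|$ are at most $e^{\chi'n}$ with probability at least $c$ in $(w_n,x)$. Therefore
\[
 \langle\mathcal A^n\mathbf 1_{U_{\chi'n+1}},\mathbf 1_{U_1}\rangle\ge c\,\|\mathbf 1_{U_1}\|_{L^2}^2 .
\]
If there were no nonzero invariant vector, \eqref{eq:gap} would bound the left-hand side by $C\kappa^ne^{d^2\chi'n}$, which tends to zero. So Lemma~\ref{lem:C0} applies again.
\end{proof}

\section{Structure of Ergodic Components}

The general form of our main result requires neither integrability nor absolute continuity.

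\begin{theorem}\label{thm:general}
Let $\Gamma$ have property (T), and let $\nu$ be ergodic. Suppose that Assumption~\ref{ass} holds and that $D$ has an invariant metric. Then $\nu$ is homogeneous of dimension at most $d$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:structure} and~\ref{thm:gap}]
By Lemma~\ref{lem:reduction}, almost every ergodic component satisfies Assumption~\ref{ass}. An invariant metric for $\mu$ is one for almost every component, which gives Theorem~\ref{thm:structure}. Log-integrability also passes to almost every component, so Proposition~\ref{prop:metric}(ii) gives Theorem~\ref{thm:gap}.
\end{proof}

For the rest of the section we assume the hypotheses of Theorem~\ref{thm:general}. We measure the position of $y$ relative to $x$ by
\[
 V(x,y)=P(x)(y-x).
\]
In these coordinates the generators act on nearby pairs almost by orthogonal maps.

\begin{lemma}\label{lem:cells}
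For every $\eps>0$ there are finitely many disjoint Borel sets $A_j$ with $\sum_j\nu(A_j)>1-\eps$ such that
\begin{equation}\label{eq:cells}
 |V(sx,sy)-O(s,x)V(x,y)|\le\eps|V(x,y)|
\end{equation}
whenever $s\in S$ and $x,y$ lie in the same $A_j$.
\end{lemma}

\begin{proof}
The left-hand side equals $|P(sx)(sy-sx-D(s,x)(y-x))|$, and $|y-x|\le|P(x)^{-1}|\,|V(x,y)|$. Choose $R\ge1$ so that $|P(sx)|\,|P(x)^{-1}|\le R$ for all $s\in S$ outside a set of measure $\eps/2$. Apply Assumption~\ref{ass} to each $s\in S$ with $\eps/(2R\,\#S)$ in place of $\eps$. Intersect the resulting sets, and cut the intersection into finitely many pieces of diameter less than the smallest $\delta$.
\end{proof}

We use this lemma twice. The first application extends Zimmer's theorem \cite{Z91} to our setting.

\begin{proposition}\label{prop:discrete}
Every indicator function has a precompact orbit in $L^2(\nu)$.
\end{proposition}

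By Theorem~\ref{thm:Mackey}, we may then identify $(X,\nu)$ with $K/L$, where $K$ is compact and metrizable. Let $m$ be the Haar measure of $K$. The identification is a Borel map $x:K\to X$, constant on the cosets $gL$, with $x_\#m=\nu$ and
\[
 x(\gamma g)=\gamma x(g)\qquad\text{for $m$-a.e. }g .
\]
It is injective on a subset of $K/L$ of full measure. Since the image of $\Gamma$ is dense, its action on $(K,m)$ by left translations is ergodic.

Right translations commute with $\Gamma$. For $h\in K$ we define the \emph{displacement field} and its median size by
\[
 v_h(g)=V\big(x(g),x(gh)\big),\qquad\ell(h)=\inf\big\{t\ge0:\ m(|v_h|\le t)\ge\tfrac12\big\}.
\]
If $h\in L$, then $v_h=0$. If $h\notin L$, then $v_h\ne0$ almost everywhere, and so $\ell(h)>0$. The function $\ell$ is bounded, because $|v_h(g)|\le\diam(X)\,|P(x(g))|$. We will often use that right translations are continuous in measure: if $h_n\to h$ and $F$ is a measurable map on $K$ with values in a Euclidean space, then $F(\cdot\,h_n)\to F(\cdot\,h)$ in measure.

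The group $\Gamma$ acts on $L^2(K,m;\R^d)$ by the isometries $f\mapsto O(\gamma,x(\cdot))^{-1}f(\gamma\,\cdot)$. Let $W$ be the space of invariant vectors:
\[
 W=\big\{w:\ w(\gamma g)=O(\gamma,x(g))\,w(g)\text{ for all $\gamma$ and a.e. }g\big\}.
\]
For $w,w'\in W$, the function $w(g)\cdot w'(g)$ is invariant, hence constant. So an orthonormal family in $W$ is orthonormal at almost every point. It follows that
\begin{equation}\label{eq:dimW}
 \dim W\le d,\qquad\text{and $|w|$ is constant for every $w\in W$.}
\end{equation}

Here is the picture behind the next statement. If $K$ were a Lie group and $x$ were smooth, small displacement fields would be close, after rescaling, to derivatives of $x$ along one-parameter subgroups. Such derivatives belong to $W$ and depend linearly on the direction. We know neither of these two facts about $K$ and $x$, but property (T) produces the same limits.

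\begin{proposition}\label{prop:key}
Let $h_n\in K\setminus L$ with $h_n\to e$. Along a subsequence there is $w\in W$ with $|w|=1$ such that, in measure,
\[
 \frac{v_{h_n}}{\ell(h_n)}\to w,\qquad\frac{v_{h_n^2}}{\ell(h_n)}\to2w,\qquad\frac{v_{h_n^{-1}}}{\ell(h_n)}\to-w .
\]
\end{proposition}

We first deduce the theorem, and then prove the two propositions.

\subsection{Proof of Theorem~\ref{thm:general}}
\emph{Step 1: $K$ may be taken to be a Lie group.} By the Peter--Weyl theorem there is a decreasing sequence of closed normal subgroups $N_n$, with trivial intersection, such that each $K/N_n$ is a Lie group. We claim that $N_n\subset L$ for some $n$.

If not, then $\sigma_n=\sup_{N_n}\ell$ is positive and finite for all $n$. Choose $h_n\in N_n$ with $\ell(h_n)>\frac23\sigma_n$. Then $h_n\notin L$, and $h_n\to e$ by compactness. Along a subsequence, Proposition~\ref{prop:key} gives $|v_{h_n^2}|/\ell(h_n)\to2$ in measure, so $\ell(h_n^2)/\ell(h_n)\to2$. On the other hand $h_n^2\in N_n$, and therefore
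\[
 \ell(h_n^2)\le\sigma_n<\tfrac32\,\ell(h_n).
\]
This contradiction proves the claim.

Replacing $K$ and $L$ by $K/N_n$ and $L/N_n$ does not change $K/L$. The definitions above, and Proposition~\ref{prop:key}, apply equally to this new presentation. So we assume from now on that $K$ is a Lie group.

\smallskip
\emph{Step 2: the dimension.} Let $k=\dim K/L$, and suppose $k\ge1$. Let $\mathfrak m$ be a linear complement of the Lie algebra of $L$ in that of $K$. Then $\dim\mathfrak m=k$, and $\exp Y\notin L$ for all small nonzero $Y\in\mathfrak m$.

For $h\notin L$ set $u_h=v_h/|v_h|$. The map $h\mapsto v_h$ is continuous in measure, and $v_h\ne0$ almost everywhere. Hence $h\mapsto u_h$ is continuous from $K\setminus L$ to $L^2(K,m;\R^d)$. With $\Pi$ the projection onto $W$, define
\[
 \Theta(Y)=\Pi\big(u_{\exp Y}-u_{\exp(-Y)}\big)\in W
\]
for small nonzero $Y\in\mathfrak m$. This map is continuous and odd. By Proposition~\ref{prop:key}, every sequence $Y_n\to0$ has a subsequence along which $\Theta(Y_n)\to2w$ with $|w|=1$. So $\Theta$ does not vanish on a sufficiently small sphere of $\mathfrak m$. The Borsuk--Ulam theorem gives $k\le\dim W$, and \eqref{eq:dimW} concludes the proof.\qed

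\subsection{Proof of Proposition~\ref{prop:discrete}}
For $r>0$ define
\[
 k_r(x,y)=\big(r+|V(x,y)|\big)^{-d-1},\qquad p_r(x,y)=\frac{k_r(x,y)}{\int k_r(x,z)\,d\nu(z)} .
\]
The polynomial decay of $k_r$ spares us any doubling assumption on $\nu$.

\smallskip
\noindent\textbf{Claim.} For every Borel set $A$ and $\nu$-a.e. $x\in A$, we have $\int_Ap_r(x,y)\,d\nu(y)\to1$ as $r\to0$.

\smallskip
By the Besicovitch differentiation theorem \cite[Chapter 2]{Mat}, almost every $x\in A$ satisfies
\[
 \lim_{t\to0}\frac{\nu(B_t(x)\setminus A)}{\nu(B_t(x))}=0,\qquad\liminf_{t\to0}\frac{\nu(B_t(x))}{t^d}>0 .
\]
Fix such a point. The ratio of $k_r(x,y)$ to $(r+|y-x|)^{-d-1}$ is bounded above and below, uniformly in $r$ and $y$. It therefore suffices to prove $I_r(X\setminus A)/I_r(X)\to0$, where
\[
 I_r(E)=\int_E(r+|y-x|)^{-d-1}\,d\nu(y)=(d+1)\int_0^\infty\frac{\nu(E\cap B_t(x))}{(r+t)^{d+2}}\,dt .
\]
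Given $\eta>0$, choose $t_0$ with $\nu(B_t(x)\setminus A)\le\eta\,\nu(B_t(x))$ for $t\le t_0$. Then $I_r(X\setminus A)\le\eta I_r(X)+t_0^{-d-1}$. Moreover $I_r(X)\ge(2r)^{-d-1}\nu(B_r(x))\to\infty$. The claim follows.

\smallskip
Next we show that the unit vectors $\xi_r=\sqrt{p_r}\in L^2(\nu\otimes\nu)$ are almost invariant under the diagonal action. Take $\eps\in(0,1)$ and the sets $A_j$ of Lemma~\ref{lem:cells}, and put $\theta=(1-\eps)^{-d-1}$. For $s\in S$ and $x,y\in A_j$, \eqref{eq:cells} gives
\[
 \theta^{-1}\le\frac{k_r(sx,sy)}{k_r(x,y)}\le\theta .
\]
Two positive functions $\varphi,\psi$ whose ratio lies in $[\theta^{-1},\theta]$ satisfy $\int\sqrt{\varphi\psi}\ge\theta^{-1/2}(\int\varphi\int\psi)^{1/2}$. Using also that $s$ preserves $\nu$, we get for $x\in A_j$
\[
 \int_{A_j}\xi_r(x,y)\,\xi_r(sx,sy)\,d\nu(y)\ge\theta^{-1/2}\Big(\int_{A_j}p_r(x,y)\,d\nu(y)\int_{sA_j}p_r(sx,y)\,d\nu(y)\Big)^{1/2}.
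\]
By the claim for $A_j$ and $sA_j$, the right-hand side tends to $\theta^{-1/2}$ for almost every $x\in A_j$. Fatou's lemma gives
\[
 \liminf_{r\to0}\,\langle\xi_r,\xi_r\circ s\rangle\ge(1-\eps)\,\theta^{-1/2}.
\]
As $\eps$ is arbitrary, $\|\xi_r\circ s-\xi_r\|\to0$. By \eqref{eq:almost}, the invariant functions $q_r=(\Pi\xi_r)^2$ satisfy $\|q_r-p_r\|_{L^1(\nu\otimes\nu)}\to0$.

Let $f=\mathbf 1_A$ and $\eta>0$. The claim for $A$ and for $X\setminus A$ shows that $\int p_r(\cdot,y)f(y)\,d\nu(y)\to f$ in $L^1(\nu)$. Choose first $r$ small and then $R$ large. The integral operator $\mathcal Q$ with kernel $\min\{q_r,R\}$ then satisfies $\|\mathcal Qf-f\|_{L^1}<\eta$. This operator is compact on $L^2(\nu)$, and it commutes with $\Gamma$ because its kernel is invariant. Hence every $f\circ\gamma$ lies within $\eta$, in $L^1$, of the precompact set $\{\mathcal Q(f\circ\gamma'):\gamma'\in\Gamma\}$. So the orbit of $f$ is totally bounded in $L^1$. As it consists of indicator functions, it is totally bounded in $L^2$ as well.\qed

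\subsection{Proof of Proposition~\ref{prop:key}}
Take $\eps\in(0,\frac12)$ and the sets $A_j$ of Lemma~\ref{lem:cells}. By continuity of right translations,
\[
 m\big\{g:\ x(g)\text{ and }x(gh_n)\text{ lie in the same }A_j\big\}\longrightarrow\sum_j\nu(A_j)>1-\eps .
\]
For almost every $g$ we have $v_{h_n}(sg)=V(sx(g),sx(gh_n))$. So for large $n$, \eqref{eq:cells} gives
\begin{equation}\label{eq:relative}
 |v_{h_n}(sg)-O(s,x(g))\,v_{h_n}(g)|\le\eps\,|v_{h_n}(g)|\qquad\text{for all }s\in S,
\end{equation}
outside a set of $g$ of measure at most $\eps$.

The fields $v_{h_n}$ need not be integrable, so we truncate them. The map $\tau(v)=v/(1+|v|)$ is a homeomorphism of $\R^d$ onto the open unit ball, and it commutes with orthogonal maps. Since $|\nabla\tau(v)|\le(1+|v|)^{-1}$, we have
\[
 |v'-v|\le\eps|v|\quad\Longrightarrow\quad|\tau(v')-\tau(v)|\le2\eps .
\]
Set $f_n=\tau(v_{h_n}/\ell(h_n))$. Inequality \eqref{eq:relative} is unchanged when $v_{h_n}$ is multiplied by a constant. Hence, for large $n$ and all $s\in S$,
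\[
 \int_K|f_n(sg)-O(s,x(g))f_n(g)|^2\,dm(g)\le4\eps^2+4\eps .
\]
As $\eps$ is arbitrary, \eqref{eq:almost} shows that the distance from $f_n$ to $W$ tends to zero.

The space $W$ is finite-dimensional and $|f_n|\le1$. So a subsequence of $f_n$ converges in $L^2$ to some $f\in W$. By the definition of $\ell$, the number $\frac12$ is a median of each $|f_n|$. By \eqref{eq:dimW}, $|f|$ is constant, and so $|f|=\frac12$. Applying $\tau^{-1}$, we obtain
\[
 v_{h_n}/\ell(h_n)\to w:=2f\quad\text{in measure},\qquad w\in W,\quad|w|=1 .
\]

For the other two limits we use the identity
\begin{equation}\label{eq:sum}
 v_{hh'}(g)=v_h(g)+P(x(g))\,P(x(gh))^{-1}\,v_{h'}(gh),
\end{equation}
which is immediate from the definition of $V$. Let $a_n$ stand for either $h_n$ or $h_n^{-1}$. Since $a_n\to e$, we have $P(x(g))P(x(ga_n))^{-1}\to\id$ and $w(ga_n)\to w(g)$ in measure. Since $m$ is right-invariant, also $v_{h_n}(ga_n)/\ell(h_n)-w(ga_n)\to0$ in measure. Thus \eqref{eq:sum} with $h=a_n$ and $h'=h_n$ gives
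\[
 \frac{v_{a_nh_n}-v_{a_n}}{\ell(h_n)}\to w\quad\text{in measure}.
\]
The choice $a_n=h_n$ yields the second limit. The choice $a_n=h_n^{-1}$ yields the third, because $v_e=0$.\qed

\section{Finite Orbits and Finite Image}

\subsection{Proof of Theorem~\ref{thm:lattice}}
Part (i) follows from Lemma~\ref{lem:reduction}, Proposition~\ref{prop:metric}(iii) and Theorem~\ref{thm:general}.

For (ii), consider a homogeneous component $K/L$, and suppose that $1\le\dim K/L\le d$. Let $K^0$ be the identity component of $K$, and let $\Gamma^0$ be its preimage in $\Gamma$. Then $\Gamma^0$ has finite index, so it is a lattice in $G$, and its image is dense in $K^0$. Since $\Gamma^0$ has finite abelianization, $K^0$ has no circle quotient and is therefore semisimple.

Some simple factor of $K^0$ acts nontrivially on $K/L$, so it has an orbit of dimension between $1$ and $d$. The group $\Gamma^0$ projects densely to the adjoint group of this factor. Theorem~\ref{thm:super}(ii) gives $c(G)\le d$, a contradiction. Hence almost every ergodic component is carried by a finite orbit.\qed

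\subsection{Proof of Theorem~\ref{thm:surface}}
\emph{Step 1: almost every orbit is finite.} By Lemma~\ref{lem:reduction}, Proposition~\ref{prop:metric}(i) and Theorem~\ref{thm:general}, almost every ergodic component is a space $K/L$ of dimension at most two. Suppose that this dimension is positive. Then $K^0$ acts transitively and isometrically on a closed curve or surface. Its image is a nontrivial compact connected Lie group of dimension at most three, so it has the circle or $\SO(3)$ as a quotient. The finite-index subgroup $\Gamma^0$ has property (T) and maps densely to this quotient. Both cases were excluded in Section~3.

\smallskip
\emph{Step 2: the image is finite.} We use standard facts on mapping class groups, for which see \cite{Primer}. Let $\mathsf g$ be the genus of $\Sigma$. Choose a set $F_0$ of $2\mathsf g+3$ points with finite orbits. Let $\Gamma_0$ be the subgroup of elements that fix $F_0$ pointwise and are isotopic to the identity. It has finite index in $\Gamma$.

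Let $F\supset F_0$ be a finite $\Gamma_0$-invariant set, and let $\Lambda$ be the image of $\Gamma_0$ in the mapping class group $\Mod(\Sigma,F)$ of the marked surface. The subgroup $\Lambda'<\Lambda$ that fixes $F$ pointwise has finite index, hence property (T). It becomes trivial when all marked points are forgotten. Forget them one at a time. By the Birman exact sequence, the kernel at each stage is trivial, or free, or the fundamental group of a closed orientable surface. Every nontrivial finitely generated subgroup of such a group surjects onto $\Z$. If $\Lambda'$ were nontrivial, its last nontrivial image would lie in one of these kernels, and so $\Lambda'$ would surject onto $\Z$. Hence $\Lambda'$ is trivial and $\Lambda$ is finite.

By Nielsen realization, each element of $\Lambda$ is represented by a conformal automorphism of $\Sigma$, for some complex structure, which induces the same permutation of $F$. This automorphism fixes the $2\mathsf g+3$ points of $F_0$. A nontrivial conformal automorphism has at most $2\mathsf g+2$ fixed points, so it is the identity. Therefore $\Gamma_0$ fixes $F$ pointwise.

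Every point with finite orbit belongs to such a set $F$, and these points are dense by Step 1. By continuity, $\Gamma_0$ acts trivially.\qed

\subsection{Proof of Theorem~\ref{thm:BV}}
By Theorem~\ref{thm:lattice}, almost every orbit is finite. A finitely generated group has countably many subgroups of finite index, so one of them fixes pointwise a set of positive volume. This subgroup has property (T). The theorem then follows from the next statement.

\begin{proposition}\label{prop:stability}
Let $\Gamma$ be a finitely generated group with no nontrivial homomorphism to $\R$. Suppose that it acts on $M$ by bi-Lipschitz homeomorphisms with $\BV$ differentials, and that its set $E$ of fixed points has positive volume. Then $E=M$.
\end{proposition}

\begin{proof}
Suppose not. The set $E$ is closed, so both $E$ and $M\setminus E$ have positive volume. Let $\partial^*E\subset E$ be the set of points at which both have positive upper density. By Federer's criterion \cite[4.5.11]{Fed}, if $\Haus^{d-1}(\partial^*E)=0$ then $E$ has zero perimeter, which is impossible as $M$ is connected. So $\Haus^{d-1}(\partial^*E)>0$.

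Let $S$ be a finite symmetric generating set. In a chart near a point of $E$, define the Lipschitz map $b(x)=(sx-x)_{s\in S}$. Its differential is of class $\BV$ and vanishes almost everywhere on $E$. By the Federer--Vol'pert theorem \cite[Theorem 3.78]{AFP}, at $\Haus^{d-1}$-almost every point $\nabla b$ has limits in mean on the two sides of some hyperplane, possibly equal. Choose such a point in $\partial^*E$. Take it as the origin, and call the two half-spaces $H^\pm$. We will show that $E$ has density one at the origin, which is a contradiction.

\smallskip
\emph{Step 1: both limits vanish.} The set $E$ has positive upper density in one of the half-spaces, say $H^-$, so the limit of $\nabla b$ on $H^-$ is zero. As $r\to0$, the maps $z\mapsto s(rz)/r$ converge locally uniformly to bi-Lipschitz homeomorphisms $s_\infty$ of $\R^d$. Each $s_\infty$ is the identity on $H^-$ and is linear on $H^+$.

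The relations of $\Gamma$ pass to the limit, since the rescaled maps are uniformly Lipschitz. We obtain a homomorphism from $\Gamma$ to the group of linear maps that fix $\partial H^+$ pointwise and preserve $H^+$. This group is $\R^{d-1}\rtimes\R_{>0}$, so the homomorphism is trivial. Therefore
\begin{equation}\label{eq:flat}
 \int_{B_r(0)}|\nabla b|\,dx=o(r^d)\qquad\text{as }r\to0 .
\end{equation}

\smallskip
\emph{Step 2: the gradient is large near every point that moves.} We claim that there are $R,c,r_0>0$ such that
\begin{equation}\label{eq:thurston}
 \fint_{B_{R|b(x)|}(x)}|\nabla b|\,dy\ge c\qquad\text{for all }x\in B_{r_0}(0)\setminus E .
\end{equation}
Otherwise, for all large $n$ there is $x_n\notin E$ with $|x_n|<n^{-2}$ at which \eqref{eq:thurston} fails for $R=n$ and $c=n^{-d-1}$. Put $t_n=|b(x_n)|\le C|x_n|$, and consider the maps
\[
 z\longmapsto\frac{s(x_n+t_nz)-x_n}{t_n},\qquad z\in B_n(0).
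\]
They are uniformly Lipschitz, and their differentials are within $C/n$ of the identity in $L^1(B_n(0))$. Along a subsequence they converge locally uniformly to translations $z\mapsto z+a_s$, with $|(a_s)_{s\in S}|=1$. The relations again pass to the limit. This gives a nontrivial homomorphism $\Gamma\to\R^d$, which proves the claim by contradiction.

\smallskip
\emph{Step 3: covering.} Let $r<r_0$ be small. Since $|b(x)|\le C|x|$, the balls in \eqref{eq:thurston} centred in $B_r(0)\setminus E$ lie in $B_{Cr}(0)$. By Vitali's lemma there is a disjoint subfamily whose fivefold enlargements cover $B_r(0)\setminus E$. From \eqref{eq:thurston} and \eqref{eq:flat} we get
\[
 \Leb^d(B_r(0)\setminus E)\le\frac{5^d}{c}\int_{B_{Cr}(0)}|\nabla b|\,dx=o(r^d).
\]
So $E$ has density one at the origin, contrary to $0\in\partial^*E$.
\end{proof}

\end{document}
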